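\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[left=2.5cm,right=2.5cm,bottom=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
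\DeclareMathOperator{\divergence}{div}

\title{Closed minimal submanifolds of spheres with negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq3$, we construct closed immersed minimal submanifolds of dimension $n$ in round spheres whose sectional curvature is negative. The curvature can be made arbitrarily close to the constant $-4n/(n-1)^2$, and every closed hyperbolic $3$-manifold has a finite cover which arises in this way. This answers in all dimensions a question that S.-T.~Yau asked for surfaces, where it was settled by Ancona, Labourie, Roig Sanchis and Toulisse. Our submanifolds are limits of equivariant mean curvature flows. We rule out singularities by dilating a limit representation to the boundary of hyperbolic space, following an idea of Caniato, Li and Song.
\end{abstract}

\maketitle
\tableofcontents

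\section{Introduction}

Let $X$ be a closed manifold of dimension $n$, minimally immersed in a round sphere of arbitrary dimension, and give $X$ the induced metric. \emph{Can the sectional curvature of $X$ be negative everywhere? Can it be nearly equal to a negative constant?} We show that the answer to both questions is yes for every $n\geq3$.

For $n=2$, the first question is Problem 101 in Yau's list \cite{Yau82}. Bryant \cite{Bryant} proved that a minimal surface in a finite dimensional sphere never has constant negative curvature. Song \cite{Song25} discovered that harmonic maps from surfaces to spheres, equivariant under random representations of large dimension, nevertheless have almost hyperbolic geometry. Building on this, Ancona, Labourie, Roig Sanchis and Toulisse \cite{ALRT} solved Yau's problem by constructing closed, almost hyperbolic minimal surfaces. The extrinsic limit of Song's maps was identified by Caniato, Li and Song \cite{CLS}. The passage from harmonic maps to minimal surfaces in these works is special to dimension two, where the failure of a harmonic map to be minimal is measured by a holomorphic quadratic differential. For $n\geq3$, we are not aware of any earlier closed minimal submanifold of a sphere with negative sectional curvature.

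\subsection{Statement of the main results}

Throughout, $n\geq3$ and $M=\Gamma\backslash\HH^n$ is a closed hyperbolic manifold. We write $g_0$ for the metric of curvature $-1$ on $M$ and on $\HH^n$, and we set
\[
\beta:=\frac{(n-1)^2}{4},\qquad c_n:=\frac{\beta}{n}.
\]
The number $\beta$ is the bottom of the $L^2$-spectrum of $\HH^n$.

We say that $\Gamma$ \emph{virtually embeds in a right-angled Artin group} if a finite index subgroup of $\Gamma$ embeds in a finitely generated right-angled Artin group. This always holds when $n=3$ \cite{Agol,HW08}. It also holds for the closed arithmetic manifolds of simplest type, which exist in every dimension \cite{BHW,HW12}.

\begin{theorem}[Almost hyperbolic minimal submanifolds]\label{thm:main}
Suppose that $\Gamma$ virtually embeds in a right-angled Artin group. Then there are finite regular covers $M_j\to M$, metrics $g_j$ on $M$ and minimal immersions $f_j:M_j\to\Sph^{N_j-1}$ into unit spheres, such that the metric induced by $f_j$ is the lift of $g_j$ and
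\[
g_j\longrightarrow c_n\,g_0\qquad\text{in }C^\infty(M).
\]
In particular, the following hold for every $\varepsilon>0$.
\begin{enumerate}[(i)]
\item For every $n\geq3$, some unit sphere contains a closed immersed minimal submanifold of dimension $n$ whose sectional curvatures all lie within $\varepsilon$ of $-\frac{4n}{(n-1)^2}$.
\item Every closed hyperbolic $3$-manifold has a finite cover which admits a minimal immersion into a unit sphere with sectional curvatures in $(-3-\varepsilon,-3+\varepsilon)$.
\end{enumerate}
\end{theorem}

We deduce this from an equivariant statement, which also describes the shape of the immersions. Let $G$ be a countable group with regular representation $\lambda_G$. Our representations are orthogonal and nonzero, and we complexify them when we evaluate them on the group ring $\CC[G]$. A representation $\rho$ is \emph{tempered} if $\|\rho(z)\|\leq\|\lambda_G(z)\|$ for all $z\in\CC[G]$. A sequence $\rho_j:G\to\mathrm{O}(N_j)$ is \emph{asymptotically tempered} if
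\begin{equation}\label{eq:AT}
\limsup_{j\to\infty}\|\rho_j(z)\|\leq\|\lambda_G(z)\|\qquad\forall\,z\in\CC[G].
\end{equation}

The \emph{Gram kernel} of a map $f$ from $\HH^n$ to a real Hilbert space is
\[
\KK_f(x,y):=\langle f(x),f(y)\rangle .
\]
It determines $f$ up to a linear isometry of the closed span of the image. We say that maps $f_j$, with possibly different targets, \emph{converge extrinsically} to $f$ if $\KK_{f_j}\to\KK_f$ in $C^\infty_{\mathrm{loc}}(\HH^n\times\HH^n)$.

Fix $o\in\HH^n$. Let $\mu$ be the visual probability measure on $\partial\HH^n$ seen from $o$, and let $b_\xi$ be the Busemann function of $\xi\in\partial\HH^n$ vanishing at $o$. The \emph{Poisson map} is
\begin{equation}\label{eq:poisson}
\PP:\HH^n\to L^2(\partial\HH^n,\mu),\qquad \PP(x)(\xi):=e^{-\frac{n-1}{2}b_\xi(x)}.
\end{equation}
It is a minimal immersion into the unit sphere, with induced metric $c_ng_0$.

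\begin{theorem}[Minimal approximation of the Poisson map]\label{thm:approx}
Let $M=\Gamma\backslash\HH^n$ be any closed hyperbolic manifold of dimension $n\geq3$. Let $\rho_j:\Gamma\to\mathrm{O}(N_j)$ be an asymptotically tempered sequence of representations with finite images. Then, for all large $j$, there are $\rho_j$-equivariant minimal immersions $f_j:\HH^n\to\Sph^{N_j-1}$ which converge extrinsically to $\PP$.
\end{theorem}

The extrinsic convergence has a consequence for minimal cones.

\begin{corollary}\label{cor:cones}
For every $n\geq5$, some Euclidean space contains a stable immersed minimal cone of dimension $n+1$ whose link is closed and has negative sectional curvature.
\end{corollary}

\vspace{1em}
\noindent\textbf{Remarks on Theorem \ref{thm:main}.}

For $n=2$ the constant $-4n/(n-1)^2$ equals $-8$, the curvature found in \cite{Song25,CLS}. Together with \cite{ALRT}, the theorem shows that closed negatively curved minimal submanifolds of spheres exist in every dimension $n\geq2$.

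We do not claim that the immersions are embeddings. The proof uses compactness and gives no bound on the dimensions $N_j$.

\vspace{1em}
\noindent\textbf{Remarks on Theorem \ref{thm:approx}.}

Equivariant immersions which are \emph{almost} minimal are easy to find (Lemma \ref{lem:initial}). The difficulty is to correct them. In directions orthogonal to the span of $\PP$, the Jacobi operator of the limit is a multiple of $-\Delta_{g_0}-\beta$, acting on equivariant maps. For the regular representation its spectrum accumulates at $0$, so one cannot expect the uniform inverse which an implicit function theorem would require. Our proof does not use the linearized equation.

\vspace{1em}
\noindent\textbf{Further questions.}

\emph{What is the smallest sphere containing a closed negatively curved minimal submanifold of dimension $n$? Are there embedded examples?} We also do not know which other negative constants can be approached in Theorem \ref{thm:main}(i), or whether the hypothesis on $\Gamma$ can be dropped when $n\geq4$.

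\subsection{Comments on the proofs and relation to prior work}

Our starting point is the argument by which Caniato, Li and Song \cite{CLS} treat equality in their energy bound. They dilate a tempered representation of a surface group to a representation of the crossed product of the boundary action. The Poisson kernel then acts by operators, and completing a square turns equality into a first order equation which can be integrated. Such dilations were considered earlier in \cite{IKS,HKS}. Here we use this uniqueness argument as an a priori estimate in an existence proof. There are three steps.
\begin{enumerate}[(1)]
\item The argument of \cite{CLS} works in every dimension, and without assuming that the map has constant norm (Lemma \ref{lem:ground}). Hence lowest eigenfunctions of the Laplacian twisted by $\rho_j$ converge extrinsically to $\PP$. After normalization, they give equivariant immersions whose volumes tend to that of $\PP$.
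\item The dilation attaches a probability measure on $\partial\HH^n$ to each unit vector. We apply the barycenter method of Besson, Courtois and Gallot \cite{BCG95} to these measures. Combined with Lemma \ref{lem:ground}, it shows that equivariant immersions with bounded geometry and almost least volume are extrinsically close to $\PP$ (Proposition \ref{prop:almost}). For the regular representation, the sharp volume bound is due to \cite{BCG95}, and the intrinsic uniqueness of minimizers is due to Song \cite{Song23}.
\item We run mean curvature flow from the immersions of step (1). The volume decreases. By step (2), as long as the second fundamental form is at most twice that of $\PP$, it is in fact close to that of $\PP$. So the flow exists for all time, and it subconverges to a minimal immersion.
\end{enumerate}

To deduce Theorem \ref{thm:main}, we need asymptotically tempered representations with finite images. For free groups these come from the work of Bordenave and Collins \cite{BC19}. For right-angled Artin groups, Magee and Thomas \cite{MT} obtained \eqref{eq:AT} without the finiteness. Finite images were obtained by Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP}, who also pointed out their relevance to Song's construction. Proposition \ref{prop:finite} is their result. We include a short proof along their lines to keep the paper self-contained.

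\section{Minimal immersions of finite covers}

This section derives Theorem \ref{thm:main} and Corollary \ref{cor:cones} from Theorem \ref{thm:approx}, whose proof occupies Sections \ref{sec:structure} and \ref{sec:flow}.

\subsection{Preliminaries on the Poisson map and extrinsic convergence}

Let $f$ be an equivariant immersion of $\HH^n$ into a unit sphere. Its induced metric descends to a metric $g_f$ on $M$, and we write $\Vol(f)$ and $\diam(f)$ for the volume and diameter of $(M,g_f)$. We denote by $\II_f$ its second fundamental form in the sphere, by $|\II_f|$ the full tensor norm with respect to $g_f$, and we set
\[
|\II_f|_{\mathrm{op}}:=\sup\big\{|\langle\II_f,\eta\rangle|\ :\ \eta\text{ a unit normal vector}\big\}.
\]

The Busemann functions satisfy
\begin{equation}\label{eq:busemann}
|db_\xi|=1,\qquad \nabla db_\xi=g_0-db_\xi\otimes db_\xi,\qquad \gamma^*db_{\gamma\xi}=db_\xi
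\end{equation}
for every isometry $\gamma$, and $e^{-(n-1)b_\xi(x)}d\mu(\xi)$ is the visual probability measure seen from $x$. It follows that $\PP$ has unit norm, that it is equivariant under the full isometry group of $\HH^n$, and that
\[
g_\PP=c_ng_0,\qquad \Delta_{g_0}\PP=-\beta\PP .
\]
Thus $\Delta_{g_\PP}\PP=-n\PP$, which says that $\PP$ is minimal. Its curvature is $-1/c_n$, so the Gauss equation gives the first of the identities
\begin{equation}\label{eq:model}
|\II_\PP|^2=\frac{n(n+1)^2}{n-1},\qquad |\II_\PP|_{\mathrm{op}}^2=\frac{2n(n+1)^2}{(n+2)(n-1)^2}.
\end{equation}
For the second, note that $\mathrm{O}(n)$ acts irreducibly on traceless symmetric $2$-tensors. Hence $\II_\PP$ is a homothety on this space, which has dimension $(n-1)(n+2)/2$.

\begin{lemma}\label{lem:continuity}
Let $f_j$ be smooth equivariant maps into unit spheres which converge extrinsically to $\PP$. Then $f_j$ is an immersion for large $j$, and $g_{f_j}\to c_ng_0$ in $C^\infty(M)$. Moreover, $|\II_{f_j}|_{\mathrm{op}}$ and each $|\nabla^k\II_{f_j}|$ converge uniformly to the corresponding constants for $\PP$.
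\end{lemma}

\begin{proof}
In coordinates, the inner product of two partial derivatives of a map $f$ at $x$ is a partial derivative of $\KK_f$ at $(x,x)$. This proves the assertion on the metrics. We have $\II_f=\nabla df+g_f\,f$. So the components of $\nabla^k\II_f$ are linear combinations of $f$ and its partial derivatives, with coefficients depending smoothly on such inner products. Hence the inner products between these components converge locally uniformly. The convergence is uniform because $M$ is compact.
\end{proof}

\subsection{Asymptotically tempered representations with finite images}

Let $\mathcal F$ be the class of countable groups which have an asymptotically tempered sequence of representations with finite images. By a diagonal argument, $G\in\mathcal F$ if and only if, for every finite $Z\subset\CC[G]$ and every $\varepsilon>0$, some representation $\rho$ with finite image satisfies $\|\rho(z)\|\leq\|\lambda_G(z)\|+\varepsilon$ on $Z$.

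Finitely generated free groups belong to $\mathcal F$. Indeed, by \cite{BC19}, if the generators are sent to independent uniform random permutations of $N$ letters, acting on the vectors in $\R^N$ with zero sum, then the norm of each element of the group ring converges in probability to its norm in the regular representation.

\begin{proposition}[\cite{GKMP}]\label{prop:finite}
A group which virtually embeds in a right-angled Artin group belongs to $\mathcal F$.
\end{proposition}

\begin{proof}
\emph{Step 1: permanence properties.} Condition \eqref{eq:AT} says that $z\mapsto(\rho_j(z))_j$ extends to a $*$-homomorphism from $C^*_r(G)$ to $\prod_j\mathrm{M}_{N_j}(\CC)/\bigoplus_j\mathrm{M}_{N_j}(\CC)$. Therefore \eqref{eq:AT} persists when $z$ has coefficients in a matrix algebra, or in any exact $C^*$-algebra, with minimal tensor norms \cite[Section 3.7]{BO}.

By restriction, $\mathcal F$ is closed under subgroups. By induction of representations and the matrix form of \eqref{eq:AT}, it is closed under finite index overgroups. Finally, let $B\in\mathcal F$ and let $F$ be a finitely generated free group, with sequences $\rho_j$ and $\tau_l$ respectively. Since $C^*_r(F)$ is exact \cite[Section 5.1]{BO}, for $z\in\CC[F\times B]$ we have
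\[
\limsup_j\,\limsup_l\|(\tau_l\otimes\rho_j)(z)\|\leq\limsup_j\|(\lambda_F\otimes\rho_j)(z)\|\leq\|\lambda_{F\times B}(z)\|.
\]
So $F\times B\in\mathcal F$.

\smallskip
\noindent\emph{Step 2: reduction.} It suffices to treat a right-angled Artin group $G$, and we induct on the number of generators. Choose a standard generator $t$. Let $S$ be the set of the others, let $B=\langle S\rangle\in\mathcal F$, and let $C<B$ be generated by the elements of $S$ adjacent to $t$. Then
\[
G=\langle B,t\mid [t,C]=1\rangle=F(X)\rtimes B,\qquad X:=B/C,
\]
where $F(X)$ is the free group on the set $X$, and $t$ is the letter given by the trivial coset.

The subgroup $C$ is a retract of the residually finite group $B$. It is therefore the intersection of a decreasing sequence of finite index subgroups $C_i$. Let $X_i:=B/C_i$ and $G_i:=F(X_i)\rtimes B$, and let $\phi_i:G\to G_i$ be the natural map. The direct product of $F(X_i)$ with the kernel of the action of $B$ on $X_i$ has finite index in $G_i$, so $G_i\in\mathcal F$ by Step 1. It remains to prove that
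\begin{equation}\label{eq:quotients}
\limsup_{i\to\infty}\|\lambda_{G_i}(\phi_i(z))\|\leq\|\lambda_G(z)\|\qquad\forall\,z\in\CC[G].
\end{equation}

\smallskip
\noindent\emph{Step 3: proof of \eqref{eq:quotients}.} The group $G$ acts on $F(X)=G/B$ and on $F(X_i)=G_i/B$. Here $t$ acts by left multiplication, and $B$ acts letter by letter. For $y$ in $X$ or $X_i$, let $|y|$ be the distance to the trivial coset in the Schreier graph defined by $S$.

Fix $L\geq1$. For large $i$, the projection $X\to X_i$ is a bijection between the balls of radius $L^2+1$, and we use it to lift letters. Let $w\in F(X_i)$ be a reduced word, $1\leq l\leq L$ and $1\leq r\leq L^2$. Consider the longest prefix of $w$ which has length at most $l$ and involves only letters $y^{\pm1}$ with $|y|\leq r$, and let $[w]_{l,r}\in F(X)$ be its lift. Let $m_w$ be the law of $[w]_{l,r}$ when $(l,r)$ is chosen uniformly. We claim that
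\begin{equation}\label{eq:almostequiv}
\|m_{sw}-s\,m_w\|_{\ell^1}\leq 2/L\qquad\forall\,s\in S\cup\{t\},\quad\forall\,w\in F(X_i).
\end{equation}
If $s\in S$, then $[sw]_{l,r}=s[w]_{l,r}$ unless, for one of the first $L$ letters $y^{\pm1}$ of $w$, exactly one of $|y|$ and $|sy|$ is at most $r$. This excludes at most $L$ of the $L^2$ values of $r$. If $w$ does not begin with $t^{-1}$, then $[tw]_{l+1,r}=t[w]_{l,r}$. If it does, then $[tw]_{l,r}=t[w]_{l+1,r}$. This proves \eqref{eq:almostequiv}.

Define an isometry $J:\ell^2(G_i)\to\ell^2(G_i\times G/B)$ by $J\delta_g:=\delta_g\otimes\sqrt{m_{gB}}$, and let $\pi$ be the permutation representation of $G$ on the target. By \eqref{eq:almostequiv},
\[
\|J\lambda_{G_i}(\phi_i(s))-\pi(s)J\|\leq\sqrt{2/L}\qquad\forall\,s\in S\cup\{t\}.
\]
Since $\phi_i$ is injective on each conjugate of $B$, the action of $G$ on $G_i\times G/B$ is free, and $\pi$ is a multiple of $\lambda_G$. Hence $\|\lambda_{G_i}(\phi_i(z))\|\leq\|\lambda_G(z)\|+O(L^{-1/2})$ for large $i$, with an implied constant depending only on $z$. Letting $L\to\infty$ gives \eqref{eq:quotients}.
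\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:cones}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\rho_j$ from Proposition \ref{prop:finite} and $f_j$ from Theorem \ref{thm:approx}. The map $f_j$ descends to a minimal immersion of $M_j:=\ker\rho_j\backslash\HH^n$, which is a finite regular cover of $M$. By Lemma \ref{lem:continuity}, the metrics $g_j:=g_{f_j}$ converge smoothly to $c_ng_0$. Their sectional curvatures therefore converge uniformly to $-1/c_n=-4n/(n-1)^2$. Assertions (i) and (ii) follow from the examples recalled before the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
For $n\geq5$, formula \eqref{eq:model} gives $|\II_\PP|^2_{\mathrm{op}}<4\leq\beta$. By Lemma \ref{lem:continuity}, the immersions just constructed satisfy $|\II_{f_j}|^2_{\mathrm{op}}<\beta$ for large $j$. Consider the minimal cone $(r,x)\mapsto rf_j(x)$. Its second fundamental form $\II$ satisfies $|\II|^2_{\mathrm{op}}\leq\beta r^{-2}$. For a normal field $Y$ with compact support in $\{r>0\}$, Hardy's inequality for the measure $r^n\,dr$ gives
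\[
\int|\nabla^\perp Y|^2\geq\int(\partial_r|Y|)^2\geq\beta\int r^{-2}|Y|^2\geq\int|\langle\II,Y\rangle|^2 .
\]
This is the stability inequality.
\end{proof}

\section{Structure of equivariant maps with small energy or volume}\label{sec:structure}

\subsection{Limits and their boundary dilations}

\begin{lemma}\label{lem:limit}
Let $\rho_j:\Gamma\to\mathrm{O}(N_j)$ be asymptotically tempered, and let $f_j:\HH^n\to\R^{N_j}$ be smooth and $\rho_j$-equivariant. Suppose that $\sup_j\sup_{\HH^n}|\nabla^kf_j|<\infty$ for every $k\geq0$, with respect to $g_0$. Then a subsequence converges extrinsically to a smooth map $f:\HH^n\to H$, equivariant under a tempered representation on a real Hilbert space $H$.
\end{lemma}

\begin{proof}
All derivatives of the kernels $\KK_{f_j}$ are uniformly bounded. So a subsequence converges to a smooth positive semidefinite kernel $\KK$, invariant under the diagonal action of $\Gamma$. Write $\KK=\KK_f$, where $f:\HH^n\to H$ has an image with dense span. The map $f$ is smooth because its kernel is, and $\rho(\gamma)f(x):=f(\gamma x)$ defines an orthogonal representation.

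Given a finite sum $v=\sum_ia_if(x_i)$ with $a_i\in\CC$, put $v_j:=\sum_ia_if_j(x_i)$. Then, for $z\in\CC[\Gamma]$,
\[
\|\rho(z)v\|=\lim_j\|\rho_j(z)v_j\|\leq\|\lambda_\Gamma(z)\|\,\|v\|.
\]
Hence $\rho$ is tempered.
\end{proof}

The next lemma is the dilation used in \cite{CLS}.

\begin{lemma}\label{lem:dilation}
Let $\rho$ be a tempered representation of $\Gamma$ on $H$. There are a complex Hilbert space $\hat H\supset H\otimes\CC$, a unitary representation $\sigma$ of $\Gamma$ on $\hat H$ extending $\rho$, and a unital $*$-representation of $C(\partial\HH^n)$ on $\hat H$, also denoted by $\sigma$, such that
\begin{equation}\label{eq:covariance}
\sigma(\gamma)\sigma(a)\sigma(\gamma)^{-1}=\sigma(a\circ\gamma^{-1})\qquad\forall\,\gamma\in\Gamma,\quad\forall\,a\in C(\partial\HH^n).
\end{equation}
\end{lemma}

\begin{proof}
The representation $\rho$ extends to $C^*_r(\Gamma)$, a unital subalgebra of the reduced crossed product $C(\partial\HH^n)\rtimes_r\Gamma$. By the theorems of Arveson and Stinespring \cite[Theorems 1.2.3 and 1.1.1]{Arveson}, the crossed product has a representation $\sigma$ on some $\hat H\supset H\otimes\CC$ such that $\sigma(\gamma)$ compresses to $\rho(\gamma)$. Both operators are unitary, so $\sigma(\gamma)$ preserves $H\otimes\CC$.
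\end{proof}

\subsection{Maps with least energy}

\begin{lemma}\label{lem:ground}
Let $f:\HH^n\to H$ be a $C^1$ map, equivariant under a tempered representation, with
\[
\int_M\|f\|^2\,dv_{g_0}=\Vol(M,g_0),\qquad\int_M|df|^2\,dv_{g_0}\leq\beta\Vol(M,g_0).
\]
Then $\KK_f=\KK_\PP$.
\end{lemma}

\begin{proof}
We follow \cite{CLS}. View $f$ as a map to the space $\hat H$ of Lemma \ref{lem:dilation}. For a tangent vector $v$, write $db(v)$ for the continuous function $\xi\mapsto db_\xi(v)$. Define a $1$-form with values in self-adjoint operators by
\[
A(v):=-\tfrac{n-1}{2}\,\sigma(db(v)).
\]
By \eqref{eq:busemann} and \eqref{eq:covariance}, for an orthonormal frame $e_1,\dots,e_n$ and $\gamma\in\Gamma$,
\[
\sum_iA(e_i)^2=\beta,\qquad\divergence A=-2\beta,\qquad A(d\gamma(v))=\sigma(\gamma)A(v)\sigma(\gamma)^{-1}.
\]
So the $1$-form $\alpha:=\langle Af,f\rangle$ and the function $|df-Af|^2$ descend to $M$, and
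\[
\divergence\alpha=-2\beta\|f\|^2+2\Real\langle df,Af\rangle,\qquad
|df-Af|^2=|df|^2-\beta\|f\|^2-\divergence\alpha .
\]
Integrating over $M$ and using the hypotheses, we get $df=Af$.

The operators $\sigma(a)$ commute and $d\,\sigma(\PP)=A\,\sigma(\PP)$. Hence $\sigma(\PP(x))^{-1}f(x)$ is constant, that is, $f(x)=\sigma(\PP(x))f(o)$. Let $\nu$ be the finite measure on $\partial\HH^n$ given by $\int a\,d\nu=\langle\sigma(a)f(o),f(o)\rangle$. Then
\[
\KK_f(x,y)=\int\PP(x)\PP(y)\,d\nu .
\]
In particular $\|f(x)\|^2=\int e^{-(n-1)b_\xi(x)}d\nu(\xi)$ is harmonic. It descends to the closed manifold $M$, so it is constant, and equal to $1$ by our normalization. A positive harmonic function on $\HH^n$ determines its boundary measure. Therefore $\nu=\mu$.
\end{proof}

\subsection{Immersions with least volume}

For a positive semidefinite $n\times n$ matrix $Q$ with trace $1$ and $\|Q\|<1$, set
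\[
\varphi(Q):=\frac{(\det Q)^{1/2}}{\det(I-Q)}.
\]
By \cite[Appendix B]{BCG95}, for $n\geq3$ we have
\begin{equation}\label{eq:BCG}
\varphi(Q)\leq\varphi(I/n)=(4c_n)^{-n/2},\qquad\text{with equality only for }Q=I/n.
\end{equation}
Moreover, every maximizing sequence tends to $I/n$. Indeed, if $\|Q\|=1-\delta$, the inequality of arithmetic and geometric means gives
\[
\varphi(Q)\leq\frac{(\delta/(n-1))^{(n-1)/2}}{\delta(1-\delta)^{n-1}}.
\]
As $\delta\to0$, this bound tends to $0$ if $n\geq4$, and to $\frac12<(\frac34)^{3/2}$ if $n=3$. So a maximizing sequence stays in a compact set on which $\varphi$ is continuous.

A \emph{reparametrization} will mean a diffeomorphism of $\HH^n$ commuting with $\Gamma$.

\begin{lemma}\label{lem:volume}
Let $f$ be a smooth immersion of $\HH^n$ into the unit sphere of $H$, equivariant under a tempered representation. If $\Vol(f)\leq\Vol(\PP)$, then $\KK_{f\circ\psi}=\KK_\PP$ for some reparametrization $\psi$.
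\end{lemma}

\begin{proof}
With $\sigma$ as in Lemma \ref{lem:dilation}, define probability measures $\nu_x$ on $\partial\HH^n$ by
\[
\int a\,d\nu_x=\langle\sigma(a)f(x),f(x)\rangle .
\]
They depend continuously on $x$ in total variation, and $\nu_{\gamma x}=\gamma_*\nu_x$. A priori they may have large atoms, so we first use a penalized barycenter.

\smallskip
\noindent\emph{Step 1: a Jacobian estimate.} For $\varepsilon\geq0$, let
\[
B^\varepsilon_x(y):=\int b_\xi(y)\,d\nu_x(\xi)+\frac\varepsilon2\dist(x,y)^2,\qquad
Q_{x,y}:=\int d_yb_\xi\otimes d_yb_\xi\,d\nu_x(\xi).
\]
We identify bilinear forms with matrices using $g_0$-orthonormal frames. Then $Q_{x,y}\geq0$ has trace $1$, and \eqref{eq:busemann} gives
\begin{equation}\label{eq:hessian}
\nabla dB^\varepsilon_x\geq I-Q_{x,y}+\varepsilon I\qquad\text{at }y,
\end{equation}
with equality if $\varepsilon=0$.

Let $\varepsilon>0$. Then $B^\varepsilon_x$ is proper and has positive definite Hessian, so it has a unique critical point $F_\varepsilon(x)$. The map $F_\varepsilon$ is smooth by the implicit function theorem, and it commutes with $\Gamma$. It therefore induces a self-map of $M$ homotopic to the identity, which is surjective.

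Put $y=F_\varepsilon(x)$ and $Q=Q_{x,y}$. Differentiating the critical point equation in the direction $v\in T_x\HH^n$ gives, for $w\in T_y\HH^n$,
\[
\nabla dB^\varepsilon_x(dF_\varepsilon(v),w)=-2\Real\big\langle\sigma(db(w))f(x),df(v)\big\rangle+\varepsilon\big\langle d_x(\exp_y^{-1})(v),w\big\rangle .
\]
We have $\|\sigma(db(w))f(x)\|^2=Q(w,w)$, and $\exp_y^{-1}$ is $1$-Lipschitz. With $\tau:=\varepsilon/(n-1)$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:CS}
\begin{split}
|\nabla dB^\varepsilon_x(dF_\varepsilon(v),w)|&\leq2\,g_f(v,v)^{1/2}Q(w,w)^{1/2}+\varepsilon|v||w|\\
&\leq\big(4g_f(v,v)+(n-1)\varepsilon|v|^2\big)^{1/2}\big(Q(w,w)+\tau|w|^2\big)^{1/2}.
\end{split}
\end{equation}
The matrix $Q_\varepsilon(x):=(Q+\tau I)/(1+n\tau)$ has trace $1$, and $I-Q_\varepsilon(x)=(I-Q+\varepsilon I)/(1+n\tau)$. Taking determinants in \eqref{eq:CS} and using \eqref{eq:hessian}, we find
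\begin{equation}\label{eq:jac}
|\Jac F_\varepsilon|\leq\varphi(Q_\varepsilon)\,\det\big(4g_f+(n-1)\varepsilon I\big)^{1/2}.
\end{equation}
By surjectivity,
\begin{equation}\label{eq:chain}
\Vol(M,g_0)\leq\int_M|\Jac F_\varepsilon|\,dv_{g_0}\leq\int_M\varphi(Q_\varepsilon)\det\big(4g_f+(n-1)\varepsilon I\big)^{1/2}dv_{g_0}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the atoms are small.} Our hypothesis reads
\begin{equation}\label{eq:hyp}
\int_M(4c_n)^{-n/2}\det(4g_f)^{1/2}\,dv_{g_0}\leq\Vol(M,g_0).
\end{equation}
Since $\det g_f>0$, it follows from \eqref{eq:BCG}, \eqref{eq:chain} and \eqref{eq:hyp} that $\varphi(Q_\varepsilon)\to\varphi(I/n)$ in $L^1(M)$ as $\varepsilon\to0$. Along a sequence, we thus have $\|Q_{x,F_\varepsilon(x)}\|\to1/n$ for almost every $x$. On the other hand, $\|Q_{x,y}\|\geq\nu_x(\{\xi\})$ for all $y$ and $\xi$. Hence every atom of $\nu_x$ has mass at most $1/n<1/2$. This holds for almost every $x$, and by continuity for every $x$.

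\smallskip
\noindent\emph{Step 3: the unpenalized barycenter.} Along a ray ending at $\xi$, the slope of the convex function $B^0_x$ tends to $1-2\nu_x(\{\xi\})>0$. So $B^0_x$ is proper. Its Hessian $I-Q_{x,y}$ is positive definite, since otherwise $\nu_x$ would be carried by the two ends of a geodesic. Consequently Step 1 is also valid for $\varepsilon=0$.

By \eqref{eq:BCG}, \eqref{eq:chain} and \eqref{eq:hyp}, we now have $Q_0=I/n$ and equality in \eqref{eq:jac} everywhere. Substituting $Q=I/n$ in \eqref{eq:CS} gives $c_nF_0^*g_0\leq g_f$, and equality in \eqref{eq:jac} says that these two forms have the same determinant. Thus $c_nF_0^*g_0=g_f$.

The map induced by $F_0$ on $M$ is therefore a covering. As it is homotopic to the identity, it is a diffeomorphism, and $\psi:=F_0^{-1}$ is a reparametrization. The map $f\circ\psi$ has unit norm and $|d(f\circ\psi)|^2=nc_n=\beta$. We conclude by Lemma \ref{lem:ground}.
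\end{proof}

\subsection{Immersions with almost least volume}

\begin{definition}
A sequence $f_j$ of equivariant immersions of $\HH^n$ into finite dimensional unit spheres has \emph{bounded geometry} if
\[
\sup_j\diam(f_j)<\infty,\qquad\inf_j\Vol(f_j)>0,\qquad\sup_j\,\sup_M|\nabla^k\II_{f_j}|<\infty\quad\forall\,k\geq0.
\]
\end{definition}

\begin{lemma}\label{lem:gauge}
Let $f_j$ have bounded geometry. After passing to a subsequence and reparametrizing, the metrics $g_{f_j}$ converge smoothly to a Riemannian metric on $M$, and $\sup_j\sup|\nabla^kf_j|<\infty$ for every $k$, with respect to $g_0$.
\end{lemma}

\begin{proof}
By the Gauss equation, the curvature tensors of the $g_{f_j}$ and all their covariant derivatives are uniformly bounded. The bounds on diameter and volume then give a lower bound on the injectivity radius \cite{Cheeger}. By smooth Cheeger--Gromov compactness \cite{Hamilton}, along a subsequence there are diffeomorphisms $\psi_j$ of $M$ such that $\psi_j^*g_{f_j}$ converges smoothly to a metric.

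By Mostow rigidity \cite{Mostow}, each $\psi_j$ is homotopic to an element of the finite group $\mathrm{Isom}(M,g_0)$. Passing to a further subsequence and precomposing with a fixed isometry, we may assume that every $\psi_j$ is homotopic to the identity. It then lifts to a reparametrization.

For an immersion $f$ into a unit sphere, differentiate $\nabla df=\II_f-g_f\,f$ repeatedly, using the connection of $g_f$ and the Weingarten formula. This expresses $\nabla^kf$ as a sum of contractions, over tangential indices, of tensors $g_f$ and $\langle\nabla^a\II_f,\nabla^b\II_f\rangle$ with one factor $f$, $df$ or $\nabla^a\II_f$. So $|\nabla^kf|$ is bounded in terms of $n$, $k$ and the $|\nabla^a\II_f|$, whatever the dimension of the sphere. Since the reparametrized metrics converge smoothly, we get uniform bounds with respect to $g_0$ as well.
\end{proof}

\begin{proposition}\label{prop:almost}
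Let $\rho_j$ be asymptotically tempered. Let $f_j$ be $\rho_j$-equivariant immersions with bounded geometry and $\limsup_j\Vol(f_j)\leq\Vol(\PP)$. Then there are reparametrizations $\psi_j$ such that $f_j\circ\psi_j$ converges extrinsically to $\PP$.
\end{proposition}

\begin{proof}
The $C^\infty_{\mathrm{loc}}$ topology is metrizable, so it suffices to show that every subsequence has a further subsequence with this property. By Lemmas \ref{lem:gauge} and \ref{lem:limit}, after extraction and reparametrization, $f_j$ converges extrinsically to a map $f$ equivariant under a tempered representation. The map $f$ has unit norm, and its induced metric is the Riemannian metric $\lim_jg_{f_j}$. So $f$ is an immersion with $\Vol(f)\leq\Vol(\PP)$. With $\psi$ given by Lemma \ref{lem:volume}, the maps $f_j\circ\psi$ converge extrinsically to $\PP$.
\end{proof}

\section{Construction of the minimal immersions}\label{sec:flow}

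In this section, $\rho_j:\Gamma\to\mathrm{O}(N_j)$ is asymptotically tempered with finite images.

\subsection{The initial immersions}

\begin{lemma}\label{lem:initial}
For large $j$ there are smooth $\rho_j$-equivariant maps $f_j^0:\HH^n\to\Sph^{N_j-1}$ which converge extrinsically to $\PP$.
\end{lemma}

\begin{proof}
By \eqref{eq:AT}, any pointwise limit of the normalized characters $N_j^{-1}\tr\rho_j$ extends to a tracial state on $C^*_r(\Gamma)$. The group $\Gamma$ has no nontrivial amenable normal subgroup, so this algebra has only one tracial state \cite{BKKO}. Hence
\begin{equation}\label{eq:characters}
N_j^{-1}\tr\rho_j(\gamma)\to0\qquad\forall\,\gamma\neq e.
\end{equation}

Equivariant maps $\HH^n\to\R^{N_j}$ are the sections of a flat bundle over $M$. Let $\beta_j$ be the lowest eigenvalue of $-\Delta_{g_0}$ on this bundle. For nonzero $h\in C_c^\infty(\HH^n)$, the columns of
\[
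T_j(x):=\sum_{\gamma\in\Gamma}h(\gamma^{-1}x)\rho_j(\gamma)
\]
are equivariant maps. By \eqref{eq:characters}, with Hilbert--Schmidt norms,
\[
\frac1{N_j}\int_M|T_j|^2\to\int_{\HH^n}h^2,\qquad\frac1{N_j}\int_M|dT_j|^2\to\int_{\HH^n}|dh|^2 .
\]
Taking the infimum of the quotient over $h$, we obtain $\limsup_j\beta_j\leq\beta$.

Let $u_j$ be an equivariant solution of $\Delta_{g_0}u_j=-\beta_ju_j$ with $\int_M\|u_j\|^2=\Vol(M,g_0)$. Each scalar component $u$ of $u_j$ satisfies the interior estimate $|\nabla^ku(x)|^2\leq C_k\int_{B(x,1)}u^2$, with $C_k$ independent of $j$. Summing over the components, we see that Lemma \ref{lem:limit} applies to every subsequence of $u_j$. Each limit satisfies the hypotheses of Lemma \ref{lem:ground}. Therefore the whole sequence $u_j$ converges extrinsically to $\PP$. In particular $\|u_j\|\to1$ in $C^\infty(M)$, and we take $f_j^0:=u_j/\|u_j\|$.
\end{proof}

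\subsection{Proof of Theorem \ref{thm:approx}}

For an equivariant immersion $f$, define
\[
\Theta(f):=\max\bigg\{\frac{\sup_M|\II_f|}{|\II_\PP|},\ \frac{\diam(f)}{\diam(\PP)},\ \frac{\Vol(\PP)}{\Vol(f)}\bigg\}.
\]
This number is unchanged by reparametrization. By Lemma \ref{lem:continuity}, it tends to $1$ along any sequence converging extrinsically to $\PP$. So, after discarding finitely many indices, the maps $f_j^0$ of Lemma \ref{lem:initial} are immersions with bounded geometry, and
\[
\Theta(f_j^0)<2,\qquad\Vol(f_j^0)\to\Vol(\PP).
\]

The map $f_j^0$ descends to the closed manifold $M_j=\ker\rho_j\backslash\HH^n$. Let $f_j^t$, for $0\leq t<t_j^*$, be the maximal mean curvature flow in $\Sph^{N_j-1}$ starting from it (Proposition \ref{prop:mcf}). By uniqueness of the flow, each $f_j^t$ is $\rho_j$-equivariant. The function $t\mapsto\Theta(f_j^t)$ is continuous, and
\begin{equation}\label{eq:monotone}
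\Vol(f_j^t)\leq\Vol(f_j^0).
\end{equation}
By Proposition \ref{prop:mcf}(iii), there are constants $C_k$, independent of $j$ and $t$, such that
\begin{equation}\label{eq:uniform}
\Theta(f_j^s)\leq2\quad\forall\,s\in[0,t]\qquad\Longrightarrow\qquad|\nabla^k\II_{f_j^t}|\leq C_k\quad\forall\,k\geq0.
\end{equation}

\medskip
\noindent\textbf{Claim.} For all large $j$, we have $\Theta(f_j^t)<2$ for every $t<t_j^*$.

\smallskip
Suppose not. Then, along a subsequence, there is a first time $t_j$ with $\Theta(f_j^{t_j})=2$. By \eqref{eq:uniform} and the definition of $\Theta$, the immersions $f_j^{t_j}$ have bounded geometry. By \eqref{eq:monotone}, $\limsup_j\Vol(f_j^{t_j})\leq\Vol(\PP)$. Proposition \ref{prop:almost} then gives $\Theta(f_j^{t_j})\to1$. This contradiction proves the claim.

\medskip
Fix $j$ as in the claim. The second fundamental form stays bounded, so $t_j^*=\infty$. By Proposition \ref{prop:mcf}(i), the mean curvature vector $\vec H$ satisfies
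\[
\int_0^\infty\!\!\int_M|\vec H|^2\,dv_{g_{f_j^t}}\,dt\leq\Vol(f_j^0).
\]
Choose times $s_l\to\infty$ along which the inner integral tends to $0$. By \eqref{eq:uniform}, the sequence $(f_j^{s_l})_l$ has bounded geometry. Its target is a fixed finite dimensional sphere. So, by Lemma \ref{lem:gauge} and the Arzel\`a--Ascoli theorem, a reparametrized subsequence converges smoothly to a $\rho_j$-equivariant immersion
\[
f_j:\HH^n\to\Sph^{N_j-1}.
\]
By the choice of the times $s_l$, this immersion is minimal. It inherits the bounds
\[
\Theta(f_j)\leq2,\qquad|\nabla^k\II_{f_j}|\leq C_k,\qquad\Vol(f_j)\leq\Vol(f_j^0).
\]

We now let $j$ vary and apply Proposition \ref{prop:almost} to the sequence $f_j$. After reparametrization, which preserves both minimality and equivariance, $f_j$ converges extrinsically to $\PP$. \qed

\appendix
\section{Mean curvature flow in spheres of arbitrary dimension}

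We recall the standard facts used in Section \ref{sec:flow}, and we check that the derivative estimates do not depend on the codimension. Our references are \cite{AB,Baker,Smoczyk}.

\begin{proposition}\label{prop:mcf}
Let $f^0$ be a smooth immersion of a closed $n$-manifold $X$ into a unit sphere. The equation $\partial_tf^t=\vec H$ has a unique maximal smooth solution by immersions starting at $f^0$, defined on an interval $[0,t^*)$. Moreover:
\begin{enumerate}[(i)]
\item the derivative of the volume is $-\int_X|\vec H|^2$;
\item if $|\II|$ is bounded on $X\times[0,t^*)$, then $t^*=\infty$;
\item if $|\II|\leq\Lambda$ on $X\times[0,t]$ and $|\nabla^a\II|\leq\Lambda_a$ at time $0$ for $1\leq a\leq k$, then $|\nabla^k\II|\leq C$ on $X\times[0,t]$, where $C$ depends only on $n,k,\Lambda,\Lambda_1,\dots,\Lambda_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For existence, uniqueness, (i) and (ii), see \cite{Smoczyk}. In a unit sphere, the evolution equations have the form \cite{AB,Baker}
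\[
(\nabla_t-\Delta)\nabla^k\II=\sum_{a+b+c=k}\langle\nabla^a\II,\nabla^b\II\rangle*\nabla^c\II+g*\nabla^k\II .
\]
Here $\nabla_t$ is a time derivative compatible with the evolving metric $g$, the brackets are the inner product of the normal bundle, and $*$ denotes a universal linear combination of contractions over tangential indices. Normal indices are contracted only inside the brackets. So by the Cauchy--Schwarz inequality, the functions $q_k:=|\nabla^k\II|^2$ satisfy
\[
(\partial_t-\Delta)q_k\leq-2q_{k+1}+C(n,k)\Big(q_k+\sum_{a+b+c=k}\sqrt{q_aq_bq_cq_k}\Big),
\]
with a constant that does not depend on the codimension.

We prove (iii) by induction on $k$. If $q_0,\dots,q_{k-1}$ are bounded as claimed, then
\[
(\partial_t-\Delta)q_k\leq D(q_k+1),\qquad(\partial_t-\Delta)q_{k-1}\leq-2q_k+D,
\]
where $D>0$ depends only on the stated quantities. Hence $q:=q_k+Dq_{k-1}$ satisfies $(\partial_t-\Delta)q\leq-Dq+D'$ for another such constant $D'$. By the maximum principle, $q$ never exceeds the larger of $D'/D$ and its initial maximum.
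\end{proof}

\end{document}
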